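\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\les}{\lesssim}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
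\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Critical wave maps on domains]{Wave maps at critical regularity on four dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps on an arbitrary smooth bounded or exterior domain in $\R^4$, with arbitrary smooth Dirichlet data and any closed target. We prove that a large solution stays smooth for a time comparable to the scale at which its critical $H^2\times H^1$ norm concentrates. Thus singularities, in the interior or on the boundary, require concentration of the critical norm. For constant boundary values and data of size $\ep$ in $H^2\times H^1$, the lifespan is at least $c\ep^{-2}$ on every domain, and it is infinite outside a star-shaped obstacle. The proofs combine local energy estimates with a gauge invariant interaction Morawetz estimate for the Hessian of the map. They use neither Strichartz estimates nor a choice of gauge.
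\end{abstract}

\maketitle

\section{Introduction}

This paper establishes regularity at the scaling exponent for the Dirichlet problem for wave maps in four space dimensions. We show that local energy estimates, together with a two-particle version of them, are enough to control a solution by its critical Sobolev norm. For large data on any smooth domain, this gives a sharp lower bound on the lifespan and a criterion for singularity formation. For small data, it gives long time existence in general and global existence outside star-shaped obstacles. No symmetry is assumed.

We first describe the problem. Let $\Om\subset\R^4$ be a domain with smooth compact boundary and outward unit normal $\nu$, so that $\Om$ is either bounded or exterior. Let $\M$ be a closed Riemannian manifold. For a map $\phi$ into $\M$, let $D$ be the pull-back of the Levi-Civita connection. We consider
\begin{equation}\label{WM}
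\left\{\begin{array}{l}
D^\al\pa_\al\phi=0,\quad x\in\Om,\ t>0,\\
\phi(t,x)=\Phi(t,x),\quad x\in\pa\Om,\ t>0,\\
\phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x),
\end{array}\right.
\end{equation}
where $\Phi:[0,\infty)\times\pa\Om\to\M$ is smooth, with bounded derivatives of every order. We call the data \emph{admissible} if they are smooth on $\overline\Om$, satisfy the compatibility conditions of all orders, and equal $(p,0)$ for large $|x|$, for some $p\in\M$. By the classical local theory (see e.g.\ \cite{Koch,SS98}), admissible data have a unique smooth solution on a maximal interval $[0,T_*)$. On bounded time intervals, $\pa\phi$ has bounded support.

The critical space for the scaling $\phi(t,x)\mapsto\phi(\rho t,\rho x)$ is $\dot H^2\times\dot H^1$. We measure it by the density
$$\cH=|D\pa\phi|^2+|\pa\phi|^4 .$$
By the equation, $\cH(t)$ is determined by $(\phi,\pa_t\phi)(t)$. For an isometric embedding $\M\subset\R^d$, it is comparable to $|\nabla^2\phi|^2+|\nabla\pa_t\phi|^2+|\pa\phi|^4$.

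Let us recall what is known. On $\R^{1+n}$, smooth data that are small in $\dot H^{n/2}\times\dot H^{n/2-1}$ give global smooth solutions. This is due to Tao \cite{Tao1,Tao2} for spheres. It was extended to other targets by Klainerman-Rodnianski \cite{KR} for $n\ge5$, by Shatah-Struwe \cite{SS02} and Nahmod-Stefanov-Uhlenbeck \cite{NSU} for $n\ge4$, and by Krieger \cite{Kr} and Tataru \cite{Ta} in low dimensions. For curved backgrounds without boundary, see Lawrie \cite{La} and Lawrie-Oh-Shahshahani \cite{LOS}.

With a boundary, there is a complete theory of equivariant maps outside a ball in $\R^3$ (Lawrie-Schlag \cite{LS}, Kenig-Lawrie-Liu-Schlag \cite{KLLS}). Without symmetry, Smith-Sogge \cite{SmSo} and Keel-Smith-Sogge \cite{KSS00} treated null form equations outside strictly convex obstacles in $\R^3$. More recently, Hou-Yin-Yuan \cite{HYY} obtained global wave maps outside star-shaped obstacles in $\R^2$, for compactly supported data that are small in a high Sobolev norm. These non-symmetric results all lie above the scaling exponent. We know of no earlier result at the critical regularity on a four dimensional domain with boundary, even locally in time.

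One difficulty is that the arguments of \cite{SS02,NSU,La} estimate the Coulomb connection through scale invariant Strichartz estimates with time exponent $2$. On general domains, part of the Euclidean Strichartz range fails (Ivanovici \cite{Iv}). The known scale invariant estimates, due to Blair-Smith-Sogge \cite{BSS} and very recently to Gao-Zhang-Zhang \cite{GZZ}, have time exponents larger than $2$.

Our first result is for large data. It places no geometric condition on the boundary and no smallness condition on $\Phi$.

\begin{thm}\label{thm-large}
There exist $\ep_0,c>0$, depending only on $\Om$ and $\M$, and $\rho_0>0$, depending also on bounds for the derivatives of $\Phi$, with the following property. If $0<\rho\le\rho_0$ and the admissible data satisfy
\begin{equation}\label{conc}
\sup_{z\in\R^4}\int_{\Om\cap B(z,\rho)}\cH(0,x)\,dx\le\ep_0^4,
\end{equation}
then $T_*>c\rho$.
\end{thm}

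Applying this at later initial times, we obtain a blow up criterion.

\begin{coro}
If $T_*<\infty$, then for all $t$ close to $T_*$,
$$\sup_{z\in\R^4}\int_{\Om\cap B(z,(T_*-t)/c)}\cH(t,x)\,dx>\ep_0^4 .$$
\end{coro}

\begin{rem}
The bound $c\rho$ is sharp in general. For $\M=\Sp^4$, the self-similar solution of \cite{BB} can be cut off outside its backward light cone, rescaled, and placed inside $\Om$. This gives data satisfying \eqref{conc} with arbitrarily small $\rho$ and $T_*\le C\rho$.
\end{rem}

Our second result is for small data. We say that $\Om$ is the exterior of a star-shaped obstacle if it is unbounded, $0\notin\overline\Om$, and $x\cdot\nu\le0$ on $\pa\Om$.

\begin{thm}\label{thm-small}
There exist $\ep_1,c>0$, depending only on $\Om$ and $\M$, with the following property. Let $\Phi\equiv p$, and let the data be admissible, equal to $(p,0)$ for large $|x|$, with
$$\int_\Om\big(|\pa\phi|^2+|D\pa\phi|^2\big)(0,x)\,dx=\ep^2,\qquad 0<\ep\le\ep_1 .$$
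Then $T_*>c\ep^{-2}$. If $\Om$ is the exterior of a star-shaped obstacle, then $T_*=\infty$, and
\begin{gather*}
\sup_{t\ge0}\int_\Om\big(|\pa\phi|^2+|D\pa\phi|^2\big)dx+\int_0^\infty\!\!\int_\Om\frac{|\pa\phi|^2+|D\pa\phi|^2}{\jx^{5/3}}\,dxdt\les\ep^2,\\
\int_0^\infty\!\!\int_\Om|\pa\phi|^3|D\pa\phi|\,dxdt\les\ep^4,\qquad
\sup_{t\ge0}\|D^2\pa\phi(t)\|_{L^2}\les\ep+\|D^2\pa\phi(0)\|_{L^2}.
\end{gather*}
\end{thm}

\begin{rem}
When $\Om=\R^4$ there are no boundary terms, and the proof gives $T_*=\infty$. After rescaling, this recovers the four dimensional regularity theorem of \cite{SS02,NSU} without Fourier analysis. We do not treat other dimensions, global existence for general nontrapping obstacles, or uniqueness of rough solutions.
\end{rem}

One ingredient of the proofs is the local energy estimate, which goes back to Morawetz \cite{Mo} and was applied to nonlinear obstacle problems in \cite{KSS02,MS}. We use multipliers of the type found in \cite{St,MS}. For the higher order estimates we commute with $\pa_t$ and recover spatial derivatives by elliptic regularity, as in Wang \cite{Wa}. The boundary traces come from the Rellich identity, cf.\ \cite{LLT}.

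The covariant energy estimate at the critical level has the error $\iint|\pa\phi|^3|D\pa\phi|$, which local energy alone does not control. The second ingredient, which is the main new one, handles this term. Below $r=|x-y|$ and $\om=(x-y)/r$. A measurable function $\chi(y,\om)$ is called an \emph{angular weight} if $0\le\chi\le1$, $\chi$ is even in $\om$, and its mean over $\om\in\Sp^3$ is at least $1/12$ for each $y$.

\begin{thm}[Interaction Morawetz estimate]\label{thm-IM}
Let $V$ be a vector bundle over $[0,T]\times\overline\Om$ with an inner product and a compatible connection $D$. Let $\Psi_\al$ and $U_{\al\be}$ be smooth sections with bounded support, such that $U_{\al\be}=U_{\be\al}$ and $U_{00}=U_{jj}$. Set
\begin{gather*}
R_1=|(D_\al\Psi_\be-U_{\al\be})|,\qquad R_2=|(D_\ga U_{\al\be}-D_\al U_{\ga\be})|,\\
A=\sup_{0\le t\le T}\int_\Om\big(|\Psi|^2+|D\Psi|^2+|U|^2\big)dx,
\end{gather*}
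\begin{align*}
m(t)={}&\int_{\pa\Om}\big(|\Psi|^2+|D\Psi|^2+|U|^2\big)dS+\int_\Om|U|R_2\,dx\\
&+\sup_y\int_\Om\Big(\frac{|U|R_1+|\Psi|R_2}{r}+\frac{|\Psi|R_1}{r^2}\Big)dx .
\end{align*}
Then there are angular weights $\chi_t$ such that, with a constant depending only on $\Om$,
\begin{equation}\label{IM}
\int_0^T\!\!\iint_{\Om\times\Om}\chi_t(y,\om)\frac{|\Psi(t,x)|^2|U(t,y)|^2}{|x-y|^3}\,dxdydt\les A\Big(A+\int_0^Tm\,dt\Big).
\end{equation}
\end{thm}

The model case is $\Psi=\pa\phi$ and $U=D\pa\phi$. Interaction Morawetz estimates were introduced for the Schr\"odinger equation in \cite{CKSTT}. Planchon-Vega \cite{PV} used them in exterior domains, controlling the boundary terms by local smoothing, and we follow that idea. For wave equations, see \cite{Do} for a different interaction functional, and \cite{KRT,WZ} for physical space proofs of bilinear estimates. The obstruction for waves is the indefinite Lagrangian term in the stress tensor. We overcome it by using conservation laws that are special to Hessians.

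The paper is arranged as follows. Section \ref{sec-Sob} collects Sobolev-type inequalities, and Section \ref{sec-LE} contains the covariant local energy estimates. Theorem \ref{thm-IM} is proved in Section \ref{sec-IM} and applied to wave maps in Section \ref{sec-WM}. The last two sections prove Theorems \ref{thm-large} and \ref{thm-small}.

\subsection{Notations}
\hfill

\noindent$\bullet$ Greek indices run from $0$ to $4$ and are raised with $\mathrm{diag}(-1,1,1,1,1)$. Latin indices run from $1$ to $4$. Repeated indices are summed, and traces are Minkowski traces. We write $\pa=(\pa_t,\nabla)$, $D=(D_t,D_x)$, $\Box=D^\al D_\al$ and $\jx=(1+|x|^2)^{1/2}$.

\noindent$\bullet$ A dot denotes the inner product. The norm $|\cdot|$ of a family of sections is the Euclidean norm of all its components. We often use $|\pa|w||\le|Dw|$. Unless stated otherwise, $\|\cdot\|$ is the norm of $L^2(\Om)$.

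\noindent$\bullet$ We extend $\nu$ to a smooth vector field with $|\nu|\le1$, supported in a collar $\Om'$ of $\pa\Om$.

\noindent$\bullet$ $X\les Y$ means $X\le CY$, where $C$ may depend on $\Om$ and $\M$. It never depends on $T$, or on the parameter $\la\in(0,1]$ used below. Except in \eqref{LE} and Section \ref{sec-small}, the dependence on $\Om$ is only through the width of a collar and bounds for the boundary charts. Such constants are therefore uniform over the dilates $\rho^{-1}\Om$, $0<\rho\le1$.

\section{Sobolev-type inequalities}\label{sec-Sob}

We begin with some standard inequalities.

\begin{lem}\label{lem-Sob}
Let $g$ be Lipschitz on $\overline\Om$ with bounded support. Uniformly in $y\in\R^4$,
\begin{gather}
\|g\|_{L^4(\Om)}+\|g\|_{L^3(\pa\Om)}+\|g/r\|\les\|\nabla g\|+\|g\|_{L^2(\pa\Om)}\les\|g\|_{H^1(\Om)},\label{S1}\\
\|g\|_{L^6(\pa\Om)}+\|g/r\|_{L^2(\pa\Om)}\les\|g\|_{H^1(\pa\Om)},\label{S2}\\
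\|g\|_{L^{4/3}(\Om)}+\|g/r\|_{L^1(\Om)}\les\|\nabla g\|_{L^1(\Om)}+\|g\|_{L^1(\pa\Om)}.\label{S3}
\end{gather}
\end{lem}

\begin{proof}
Integration along normals bounds the $L^2$ norm of $g$ in the collar by the middle term of \eqref{S1}. We extend $g$ by reflection and a cutoff, and apply the Sobolev, trace and Hardy inequalities in $\R^4$. This gives \eqref{S1}.

For \eqref{S2}, we use the three dimensional Sobolev and Hardy inequalities in boundary charts. Here $2r\ge|x-y^*|$ for $x\in\pa\Om$, where $y^*$ is a point of $\pa\Om$ nearest to $y$.

The right side of \eqref{S3} is the total variation of the extension of $g$ by zero. So \eqref{S3} follows from the $L^1$ Sobolev and Hardy inequalities in $\R^4$.
\end{proof}

The next lemma explains how \eqref{IM} will be used. It exploits the fact that $r^{-3}dx=dr\,d\om$ in $\R^4$.

\begin{lem}\label{lem-line}
Let $\chi$ be an angular weight, let $f\ge0$ be Lipschitz on $\overline\Om$ with bounded support, and let $g\in L^2(\Om)$. Put $W=\iint_{\Om\times\Om}\chi(y,\om)r^{-3}f(x)^2g(y)^2dxdy$. Then
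\begin{equation}\label{X1}
\int_\Om f^3|g|\,dx\les W^{1/2}\big(\|\nabla(f^4)\|_{L^1(\Om)}+\|f^4\|_{L^1(\pa\Om)}\big)^{1/2}.
\end{equation}
Moreover, for $y\in\Om$ and $0<\la\le1$,
\begin{equation}\label{X2}
\la f(y)^2\les\int_{\Om\cap B(y,1)}\chi(y,\om)r^{-3}\big(f^2+\la^2|\nabla f|^2\big)dx .
\end{equation}
\end{lem}

\begin{proof}
Extend $f$ and $g$ by zero. On the line $\{z+s\om:s\in\R\}$, with $z\in\om^\perp$,
$$\int\chi f^3|g|\,ds\le\big(\operatorname*{ess\,sup}_sf^4\big)^{1/2}\Big(\int f^2ds\int\chi g^2ds\Big)^{1/2}.$$
We integrate in $z$ and $\om$ and use the Cauchy-Schwarz inequality. The left side dominates $\int f^3|g|$. The integral of $\int f^2ds\int\chi g^2ds$ equals $2W$. For each $\om$, the integral in $z$ of $\operatorname{ess\,sup}_sf^4$ is at most the total variation of $f^4$. This proves \eqref{X1}.

Each $y\in\Om$ lies in a ball of fixed radius $r_0$ contained in $\Om$. For a suitable unit vector $\om_0$, the chord of this ball through $y$ in the direction $\om$ has length at least $2r_0|\om\cdot\om_0|$. Fix $\de>0$ so that $\{|\om\cdot\om_0|\le\de\}$ has normalized measure at most $1/24$. In every other direction there is a segment in $\Om$ through $y$ of length $\la\min(1,r_0\de)$. On this segment $\la f(y)^2\les\int(f^2+\la^2|\nabla f|^2)ds$. Multiplying by $\chi$ and integrating in $\om$ gives \eqref{X2}.
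\end{proof}

\section{Local energy estimates}\label{sec-LE}

In this section $V$ and $D$ are as in Theorem \ref{thm-IM}, and $\cR$ is the pointwise norm of the curvature $[D_\al,D_\be]$. Sections are smooth with bounded support, and space-time integrals are over $[0,T]\times\Om$.

\subsection{Multiplier estimates}

\begin{lem}\label{lem-LE}
Let $w$ be a section vanishing on $\pa\Om$, and let $F=|\Box w|+\cR|w|$. Then
\begin{gather}
\sup_t\|Dw\|^2\les\|Dw(0)\|^2+\iint F|Dw|,\label{EN}\\
\int_0^T\!\!\int_{\pa\Om}|Dw|^2\les\sup_t\|Dw\|^2+\int_0^T\!\!\int_{\Om\cap\Om'}\big(|Dw|^2+F|Dw|\big).\label{RE}
\end{gather}
If $\Om$ is the exterior of a star-shaped obstacle, then also
\begin{equation}\label{LE}
\iint\jx^{-5/3}|Dw|^2\les\sup_t\|Dw\|^2+\iint F\Big(|Dw|+\frac{|w|}{|x|}\Big).
\end{equation}
\end{lem}

\begin{proof}
The stress tensor of $w$ has divergence $\Box w\cdot D_\be w+D^\al w\cdot[D_\al,D_\be]w$, which is $O(F|Dw|)$. This gives \eqref{EN}. Let $L_w=|D_tw|^2-|D_xw|^2$. Since $Dw$ is normal on the boundary, for a vector field $X(x)$ we have
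\begin{equation}\label{mult1}
\begin{split}
\frac d{dt}\int_\Om D_tw\cdot D_Xw={}&-\int_\Om\Big(\pa_jX_k\,D_jw\cdot D_kw+\frac12(\dv X)L_w\Big)\\
&+\frac12\int_{\pa\Om}(X\cdot\nu)|Dw|^2+O\Big(\int_\Om|X|F|Dw|\Big).
\end{split}
\end{equation}
The choice $X=\nu$ gives \eqref{RE}. For a function $\ell(x)$ we also have
\begin{equation}\label{mult2}
\frac d{dt}\int_\Om\ell\,w\cdot D_tw=\int_\Om\Big(\ell L_w+\frac12\Delta\ell\,|w|^2-\ell\,w\cdot\Box w\Big).
\end{equation}
With $s=|x|$ and $f(s)=1-(1+s)^{-2/3}$, take
\begin{equation}\label{choice}
X=f(s)\,x/s,\qquad \ell=3f(s)/(2s).
\end{equation}
As $f$ is concave and $f(0)=0$, we have $f/s\ge f'$ and $\Delta\ell=\frac32s^{-3}(s^2f''+sf'-f)\le0$. Also $X\cdot\nu\le0$ on $\pa\Om$. Apart from the terms containing $F$ or $\Box w$, the sum of the right sides of \eqref{mult1} and \eqref{mult2} is thus at most
$$-\int_\Om\Big(\frac{f'}2\big(|D_tw|^2+|D_sw|^2\big)+\Big(\frac fs-\frac{f'}2\Big)\big(|D_xw|^2-|D_sw|^2\big)\Big)\le-\frac12\int_\Om f'|Dw|^2 .$$
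We integrate in time, using \eqref{S1} for the terms at $t=0,T$, and obtain \eqref{LE}.
\end{proof}

\subsection{An elliptic estimate}

\begin{lem}\label{lem-ell}
Let $\zeta=1$ or $\zeta=\jx^{-5/6}$. Let $\theta=(\theta_1,\dots,\theta_4)$ be sections with $\theta_j=\nu_j\theta_\nu$ on $\pa\Om$, where $\theta_\nu=\nu_k\theta_k$. Write $\dv\theta=D_j\theta_j$ and $\curl\theta=(D_j\theta_k-D_k\theta_j)$. Then
$$\|\zeta D_x\theta\|\les\|\zeta\dv\theta\|+\|\zeta\curl\theta\|+\|\zeta(1+\cR^{1/2})\theta\| .$$
\end{lem}

\begin{proof}
Since $|\nabla\zeta|\les\zeta$, we may replace $\theta$ by $\zeta\theta$ and assume $\zeta=1$. We have
$$|D_x\theta|^2=\tfrac12|\curl\theta|^2+|\dv\theta|^2+\pa_j\big(\theta_k\cdot D_k\theta_j-\theta_j\cdot D_k\theta_k\big)+O(\cR|\theta|^2).$$
The boundary flux is $-\theta_\nu\cdot(\de_{jk}-\nu_j\nu_k)D_k\theta_j$. It involves only tangential derivatives of $\theta_j=\nu_j\theta_\nu$, and so equals $-(\dv_{\pa\Om}\nu)|\theta_\nu|^2$. We conclude by the trace inequality $\|\theta\|^2_{L^2(\pa\Om)}\les\|\theta\|(\|\theta\|+\|D_x\theta\|)$.
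\end{proof}

\section{Interaction Morawetz estimate}\label{sec-IM}

In this section we prove Theorem \ref{thm-IM}.

\subsection{Conservation laws}
Write $\tau=U_{00}$, $h_j=U_{0j}$ and $H_{jk}=U_{jk}$, so that $\tau=H_{jj}$. Modulo $O(R_2)$, the tensor $D_\ga U_{\al\be}$ is symmetric in all its indices. In particular, modulo $O(R_2)$,
\begin{equation}\label{cod}
D_t\tau=D_jh_j,\qquad D_th_j=D_j\tau=D_kH_{jk},\qquad D_tH_{jk}=D_jh_k .
\end{equation}
We introduce the real valued densities
\begin{align*}
E&=\tfrac12\big(|\tau|^2+2|h|^2+|H|^2\big),& P_j&=\tau\cdot h_j+h_k\cdot H_{jk},\\
L&=|\tau|^2-|H|^2,& S_{jk}&=h_j\cdot h_k+H_{jl}\cdot H_{kl},\\
M_{jkl}&=h_j\cdot H_{kl}+h_k\cdot H_{jl},& N_{jk}&=\tfrac12L\de_{jk}-\tau\cdot H_{jk}+H_{jl}\cdot H_{kl},\\
e&=\tfrac12|\Psi|^2,& J_\al&=\textstyle\sum_\be\Psi_\be\cdot U_{\al\be},
\end{align*}
and extend them by zero to $\R^4$. Here $N$ is the second Newton tensor of $H$, cf.\ \cite{Re}. Differentiating a zero extension in $x$ produces a measure on $\pa\Om$. Accordingly, we define the measures
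\begin{gather*}
\mu_2=|U|R_2\,dx+|U|^2dS,\qquad \mu_0=|\Psi|R_1\,dx+|\Psi|^2dS,\\
\mu_1=(|U|R_1+|\Psi|R_2)\,dx+|\Psi||U|\,dS,
\end{gather*}
where $dx$ is restricted to $\Om$. We write $f\equiv_ig$ if $f-g$ is a measure bounded by $C\mu_i$. The product rule, \eqref{cod} and the symmetry of $DU$ give
\begin{gather}
\pa_tE\equiv_2\pa_jP_j,\qquad \pa_tP_j\equiv_2\pa_kS_{jk}+\tfrac12\pa_jL,\label{c1}\\
\pa_tS_{jk}\equiv_2\pa_lM_{jkl},\qquad \pa_jN_{jk}\equiv_20,\label{c2}\\
\pa_tM_{jkl}\equiv_2\pa_m(H_{jm}\cdot H_{kl}+H_{km}\cdot H_{jl})+\pa_l(h_j\cdot h_k-H_{jm}\cdot H_{km}),\label{c3}\\
\pa_\al e\equiv_0J_\al,\qquad \pa_tJ_0-\pa_jJ_j\equiv_1L .\label{c4}
\end{gather}
By \eqref{S1} and \eqref{S2},
\begin{equation}\label{err}
\begin{gathered}
\sup_y\int\big(E+r^{-1}|J|+r^{-2}e\big)dx\les A,\\
\mu_2(\R^4)+\sup_y\int\big(r^{-1}d\mu_1+r^{-2}d\mu_0\big)\les m .
\end{gathered}
\end{equation}

\subsection{The monotonicity formula}
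Subscripts on $r$ denote derivatives of the kernel $|x|$. Thus
$$r_{jk}=\frac{\de_{jk}-\om_j\om_k}r,\quad \Delta r=\frac3r,\quad (r^{-1})_{jk}=\frac{3\om_j\om_k-\de_{jk}}{r^3},\quad \Delta^2r=-\frac3{r^3}.$$
All derivatives of $r$ up to order four are locally integrable in $\R^4$, so no point masses occur below.

Let $I=\iint r_jP_j(x)E(y)\,dxdy$. By \eqref{c1} and \eqref{err},
$$-\frac{dI}{dt}=\iint\Big(r_{jk}\big(S_{jk}(x)E(y)-P_j(x)P_k(y)\big)+\frac12\Delta r\,L(x)E(y)\Big)+O(Am).$$
Put $U_0=(U_{0\be})_\be$, and $U_\xi=(\xi_jU_{j\be})_\be$ for $\xi\in\R^4$. We substitute $E=|U_0|^2-\frac12L$ in the first term and $E=S_{jj}+\frac12L$ in the last. After symmetrizing in $x$ and $y$, we get
\begin{equation}\label{I1}
-\frac{dI}{dt}=\iint Q+\frac12\int Lq+\frac34\iint\frac{L(x)L(y)}r+O(Am).
\end{equation}
Here $q=K_{jk}*S_{jk}$ with $K_{jk}=\de_{jk}\Delta r-r_{jk}$, and
$$Q=\frac1{2r}\sum_\xi\big|U_\xi(x)\otimes U_0(y)-U_0(x)\otimes U_\xi(y)\big|^2,$$
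where $\xi$ runs over an orthonormal basis of $\om^\perp$. The third term of \eqref{I1} is nonnegative, because $|x|^{-1}$ has a positive Fourier transform. It remains to treat $\int Lq$.

Define $q_1=\pa_lK_{jk}*M_{jkl}$ and
$$q_2=2\pa_l\pa_mK_{jk}*(H_{jm}\cdot H_{kl})+\Delta K_{jk}*(h_j\cdot h_k-H_{jm}\cdot H_{km}).$$
By \eqref{c2} and \eqref{c3},
$$\pa_tq=q_1+O(r^{-1}*\mu_2),\qquad \pa_tq_1=q_2+O(r^{-2}*\mu_2).$$
Also $|q|\les r^{-1}*E$ and $|q_1|+|\nabla q|\les r^{-2}*E$. We now use \eqref{c4} to integrate by parts twice. All the errors are controlled by \eqref{err}, and we obtain
\begin{equation}\label{I2}
\int Lq=\frac d{dt}\int(J_0q-eq_1)+\int e\,(q_2-\Delta q)+O(Am).
\end{equation}

To compute $q_2-\Delta q$, let $H_\om=(\om_kH_{jk})_j$ and $H_{\om\om}=\om_j\om_kH_{jk}$. Differentiating $r_{jk}$ twice more gives
$$r_{jklm}H_{jm}\cdot H_{kl}=r^{-3}\big(-|\tau|^2-2|H|^2+6\tau\cdot H_{\om\om}+12|H_\om|^2-15|H_{\om\om}|^2\big).$$
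The terms containing $h$ cancel in $q_2-\Delta q$, and we find
\begin{align*}
q_2-\Delta q&=2\int\big(2\Delta r_{jk}\,H_{jl}\cdot H_{kl}-\Delta^2r\,|H|^2-r_{jklm}H_{jm}\cdot H_{kl}\big)dy\\
&=2\int r^{-3}\big(L-6\tau\cdot H_{\om\om}+6|H_\om|^2+15|H_{\om\om}|^2\big)dy\\
&=4(r^{-1})_{jk}*N_{jk}+30\int r^{-3}|H_{\om\om}(y)|^2dy .
\end{align*}
In the last step we used $N_{jj}=L$ and $\om_j\om_kN_{jk}=\frac12L-\tau\cdot H_{\om\om}+|H_\om|^2$.

By \eqref{c2}, $(r^{-1})_{jk}*N_{jk}=O(r^{-2}*\mu_2)$. This term therefore contributes $O(Am)$ to \eqref{I2}. By \eqref{err}, the functional $I+\frac12\int(J_0q-eq_1)$ is $O(A^2)$. Integrating \eqref{I1} and \eqref{I2} in time, we arrive at
\begin{equation}\label{mono}
\int_0^T\!\!\iint\Big(Q+\frac{15\,e(x)|H_{\om\om}(y)|^2}{r^3}\Big)dxdydt\les A\Big(A+\int_0^Tm\,dt\Big).
\end{equation}

\subsection{Coercivity}
Fix $t$ and $y$, and let $\de>0$ be a small absolute constant. We shall choose $\chi$ so that
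\begin{equation}\label{coer}
|U(y)|^2\int\chi r^{-3}e\,dx\les\int\Big(Q+\frac{e(x)|H_{\om\om}(y)|^2}{r^3}\Big)dx+m|U(y)|^2 .
\end{equation}
Together with \eqref{mono}, this proves \eqref{IM}. If $U(y)=0$, we take $\chi=1$. Otherwise there are two cases, in which $h$ and $H$ are evaluated at $y$.

Suppose first that $|H|>\de|h|$, so that $|U(y)|\les|H|$. Take $\chi=|H_{\om\om}|^2/|H|^2$. The mean of $|H_{\om\om}|^2$ over $\Sp^3$ is $(|\tau|^2+2|H|^2)/24$. Hence $\chi$ is an angular weight, and \eqref{coer} is immediate.

Suppose next that $|H|\le\de|h|$. Take $\chi=(1-2|\om_jh_j|^2/|h|^2)_+$, whose mean is at least $1/2$. We have
$$2rQ=\sum_\xi\big(|U_\xi(x)|^2|U_0(y)|^2+|U_0(x)|^2|U_\xi(y)|^2-2\,\xi_jP_j(x)\,\xi_kP_k(y)\big).$$
Where $\chi>0$, both $|U_0(y)|^2$ and $\sum_\xi|U_\xi(y)|^2$ are at least $|h|^2/2$, while $|P(y)|\le3\de|h|^2$. Since $U$ is symmetric and trace free, $|U(x)|^2\les|U_0(x)|^2+\sum_\xi|U_\xi(x)|^2$. For small $\de$ it follows that
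$$\chi r^{-1}|U(x)|^2|U(y)|^2\les Q .$$
Finally, $\dv_x(\chi\om r^{-2})=\chi r^{-3}$. So \eqref{c4} and \eqref{err} give
$$\int\chi r^{-3}e\,dx\le\int\chi r^{-2}|\Psi||U|\,dx+Cm\le\frac12\int\chi r^{-3}e\,dx+\int\chi r^{-1}|U|^2dx+Cm .$$
The last two displays imply \eqref{coer}. This completes the proof of Theorem \ref{thm-IM}.

\section{Estimates for wave maps}\label{sec-WM}

Let $\phi$ be the solution of \eqref{WM}, let $T<T_*$, and write $\psi_\al=\pa_\al\phi$.

\subsection{Structure equations}
We have
$$D_\al\psi_\be=D_\be\psi_\al,\qquad D^\al\psi_\al=0,\qquad [D_\al,D_\be]=\Rm(\psi_\al,\psi_\be),$$
where $\Rm$ is the curvature tensor of $\M$. In particular $\cR\les|\psi|^2$. Let $\cC$ stand for any constant coefficient combination of the terms $\Rm(\psi_\al,\psi_\be)\psi_\ga$. Then
$$|\cC|\les|\psi|^3,\qquad|D\cC|\les|\psi|^2|D\psi|+|\psi|^4 .$$
Modulo $\cC$, the tensor $D_\al D_\be\psi_\ga$ is symmetric and trace free in every pair of indices. In particular $\Box\psi=\cC$.

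To treat the critical norm and the $H^3$ norm together, we fix $\la\in(0,1]$ and set
$$\Psi_\be=(\psi_\be,\la D_\be\psi_0,\dots,\la D_\be\psi_4),\qquad \cF=|\psi|^2|\Psi|+\la|\psi|^4 .$$
Thus $|\Psi|^2=|\psi|^2+\la^2|D\psi|^2$ and $|D\Psi|^2=|D\psi|^2+\la^2|D^2\psi|^2$. Let $U_{\al\be}$ be the symmetric trace free part of $D_\al\Psi_\be$, so that $U=D\Psi-(0,\la\cC)$. Commuting derivatives, we find, in the notation of Theorem \ref{thm-IM},
\begin{equation}\label{str}
|U|\les|D\Psi|,\qquad R_1\les\la|\psi|^3,\qquad R_2+|\Box\Psi|+\cR|\Psi|\les\cF .
\end{equation}

The vector fields $Z_0=\pa_t$ and $Z_j=\pa_j-\nu_j\nu_k\pa_k$ are tangent to the boundary. Every symmetric trace free $2$-tensor $Y$ satisfies
\begin{equation}\label{alg}
|Y|\les\sum_\be|Y(\cdot,Z_\be)| .
\end{equation}
To see this, suppose that the right side vanishes. If $|\nu|<1$, the $Z_\be$ form a basis, and $Y=0$. If $|\nu|=1$, then $Y$ is a trace free multiple of $\nu\otimes\nu$, and again $Y=0$. Now \eqref{alg} follows by compactness.

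Consider the family of tangential derivatives
$$u=\big(\psi(Z_\be),\ \la D_{Z_\al}(\psi(Z_\be))\big)_{\al,\be}.$$
Its boundary values are determined by $\Phi$. Its components are combinations of those of $\Psi$, with coefficients that are bounded together with their derivatives. Hence
\begin{equation}\label{u1}
|Du|\les|\Psi|+|D\Psi|,\qquad|\Box u|+\cR|u|\les\cF+|\Psi|+|D\Psi| .
\end{equation}
Applying \eqref{alg} once to $D\psi$, and twice to the symmetric trace free part of $D^2\psi$, we get conversely
\begin{equation}\label{u2}
|D\Psi|\les|Du|+|\Psi|+\la|\psi|^3 .
\end{equation}

\subsection{The space-time bound}
For $G\subset\R^4$, define
\begin{gather*}
a_G(t)=\int_{\Om\cap G}\big(|\Psi|^2+|D\Psi|^2\big),\qquad b_G(t)=\int_{\pa\Om\cap G}\big(|\Psi|^2+|D\Psi|^2\big),\\
n_G(t)=\int_{\Om\cap G}\big(|\Psi|^3|D\Psi|+\la|\psi|^2|D\Psi|^2\big)+\int_{\pa\Om\cap G}|\Psi|^4 .
\end{gather*}
We work in two settings at once.
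\begin{itemize}
\item In the \emph{global setting}, $G_k=\R^4$ for all $k$, $\eta=1$ and $\kappa=0$.
\item In the \emph{local setting}, $G_k=B(z,k)$ for some $z\in\R^4$, $\eta$ is a standard cutoff equal to $1$ on $G_2$ and supported in $G_3$, $\kappa=1$, and $T\le1$.
\end{itemize}
In both settings we put
$$\cA=\sup_z\sup_{t\le T}a_{G_1},\qquad\cB=\sup_z\int_0^Tb_{G_1}dt,\qquad\cN=\sup_z\int_0^Tn_{G_1}dt .$$
These quantities are finite and continuous in $T$. We abbreviate $a=a_{G_5}$, $b=b_{G_5}$ and $n=n_{G_5}+\kappa a^2$. By covering,
$$a\les\cA,\qquad\int_0^Tb\,dt\les\cB,\qquad\int_0^Tn\,dt\les\cN+\kappa T\cA^2 .$$

\begin{lem}\label{lem-nl}
Assume $\cA\le1$. With all integrals restricted to $G_3$, and uniformly in $y$, we have
\begin{gather}
\|\Psi\|_{L^4}^2+\|\Psi/r\|^2+\|\Psi\|_{L^2(\pa\Om)}^2+\la\||\psi|^2\|_{L^4}\les a,\label{n1}\\
\int_{\pa\Om}|\Psi|^4\les ab,\qquad\la^2\int_{\pa\Om}|\psi|^6\les a^2b,\label{n2}\\
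\||\Psi|^4\|_{L^{4/3}}+\||\Psi|^4/r\|_{L^1}+\la\||\psi||\Psi|\|_{L^4}^2+\la\||\psi||\Psi|/r\|^2\les n,\label{n3}\\
\int_\Om\cF\Big(|D\Psi|+\frac{|\Psi|}r\Big)+\la\int_\Om|\psi|^3\Big(\frac{|D\Psi|}r+\frac{|\Psi|}{r^2}\Big)\les n,\label{n4}\\
\int_\Om\big(\la|\psi|^3|\Psi|^3+\la^3|\psi|^8\big)\les an .\label{n5}
\end{gather}
\end{lem}

\begin{proof}
In the local setting we apply Lemma \ref{lem-Sob} after multiplying by cutoffs. We first obtain $\|\Psi\|^2_{L^4(\Om\cap G_4)}\les a$. The terms that later cutoffs produce in \eqref{n3} are then bounded by $\kappa\int_{\Om\cap G_4}|\Psi|^4\les\kappa a^2$, which is included in $n$.

Apply \eqref{S1} to $|\Psi|$ and to $\la|\psi|^2$, noting that $\la|\psi|^2+\la|\nabla|\psi|^2|\les|\Psi|^2$. This gives \eqref{n1}, and also
$$\|\Psi\|^2_{L^3(\pa\Om)}+\la\||\psi|^2\|_{L^3(\pa\Om)}\les a .$$
By \eqref{S2}, $\|\Psi\|^2_{L^6(\pa\Om)}\les b$. H\"older's inequality now yields \eqref{n2}.

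For \eqref{n3}, apply \eqref{S3} to $|\Psi|^4$ and \eqref{S1} to $|\psi||\Psi|$. Here we use
$$\la\big|\nabla(|\psi||\Psi|)\big|^2\les\la|D\psi|^2|\Psi|^2+\la|\psi|^2|D\Psi|^2\le|\Psi|^3|D\Psi|+\la|\psi|^2|D\Psi|^2 .$$

Write $g=|\psi||\Psi|$. Then
\begin{gather*}
\cF|D\Psi|\le|\Psi|^3|D\Psi|+\la|\psi|^2|D\Psi|^2+\la g^2|\psi|^2,\qquad
\frac{\cF|\Psi|}r\le\frac{|\Psi|^4}r+\la\frac gr\,g|\psi|,\\
\la|\psi|^3\Big(\frac{|D\Psi|}r+\frac{|\Psi|}{r^2}\Big)\le\la|\psi|^2|D\Psi|^2+2\la\frac{g^2}{r^2},\\
\la|\psi|^3|\Psi|^3+\la^3|\psi|^8\le(\la|\psi|^2)|\Psi|^4+(\la|\psi|^2)^2\la g^2 .
\end{gather*}
So \eqref{n4} and \eqref{n5} follow from \eqref{n1}, \eqref{n3} and H\"older's inequality.
\end{proof}

\begin{prop}\label{prop-N}
There is $\de_0>0$ such that, in either setting, $\cA\le\de_0$ implies
$$\cN\les\cA(\cA+\cB).$$
\end{prop}

\begin{proof}
We apply Theorem \ref{thm-IM} to $\eta\Psi$ and $\eta U$. The cutoff adds $O(\kappa|\Psi|)$ to $R_1$ and $O(\kappa|U|)$ to $R_2$. By \eqref{str}, \eqref{n1} and \eqref{n4}, we have $m\les b+n+\kappa a$. Therefore the quantity
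$$W(t)=\iint\chi_tr^{-3}|\eta\Psi(x)|^2|\eta U(y)|^2dxdy$$
satisfies
\begin{equation}\label{Wb}
\int_0^TW\,dt\les\cA(\cA+\cB+\cN).
\end{equation}
Use \eqref{X1} with $f=\eta|\Psi|$ and $g=\eta|U|$, and \eqref{X2} with $f=|\psi|$. This gives
$$\int_{\Om\cap G_1}|\Psi|^3|U|\les(Wn)^{1/2},\qquad\la\int_{\Om\cap G_1}|\psi|^2|U|^2\les W .$$
Since $|D\Psi|\les|U|+\la|\psi|^3$, we deduce from \eqref{n2} and \eqref{n5} that
$$n_{G_1}\les(Wn)^{1/2}+W+an+ab .$$
We integrate in time, take the supremum in $z$, and use Young's inequality and \eqref{Wb}. The result is $\cN\le\frac12\cN+C\cA(\cA+\cB+\cN)$, which proves the claim for small $\de_0$.
\end{proof}

\subsection{Continuation}

\begin{lem}\label{lem-cont}
If $T_*<\infty$, then $\|\psi\|+\|D\psi\|+\|D^2\psi\|$ is unbounded on $[0,T_*)$.
\end{lem}

\begin{proof}
Suppose that it is bounded. In this proof, constants may depend on the solution. Embed $\M\subset\R^d$ isometrically. The equation becomes $\pa^\al\pa_\al\phi=\mathcal Q$, where $\mathcal Q$ is quadratic in $\pa\phi$, with coefficients that are smooth in $\phi$. Let
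$$X_s=\sum_{|I|\le s}\|\pa^I\pa\phi\|,\qquad Y_s=\sum_{|I|\le s}\|\pa^I\mathcal Q\| .$$
We have $\pa\psi=D\psi+O(|\psi|^2)$ and $\pa^2\psi=D^2\psi+O(|\psi||D\psi|+|\psi|^3)$. So $X_2$ is bounded, by Sobolev embedding.

Subtract from $\phi$ a smooth extension of $\Phi$, apply the energy inequality to $\pa_t^s$ of the difference, and use elliptic regularity. This gives the standard estimate
$$X_s(t)\le C_s+C_s\int_0^t(X_s+Y_s)\,dt' .$$
The embeddings $H^1\subset L^4$ and $H^2\subset L^q$, $2\le q<\infty$, give $Y_3\les(1+\|\pa\phi\|_{L^\infty})(1+X_3)$. The Brezis-Wainger inequality \cite{BW} gives $\|\pa\phi\|_{L^\infty}\les\log(2+X_3)$. Hence $X_3$ is bounded, by Gronwall's inequality. For $s\ge4$, the same embeddings give $Y_s\les1+X_s$ once $X_{s-1}$ is bounded. By induction, all $X_s$ are bounded. Thus $\phi$ is smooth up to $t=T_*$ and can be continued, a contradiction.
\end{proof}

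\section{The problem with large data}

In this section we prove Theorem \ref{thm-large}, working in the local setting.

Replace $\phi$ by $\phi(\rho t,\rho x)$ and $\Om$ by $\rho^{-1}\Om$, where $\rho\le\rho_0\le1$. Our constants are uniform under this dilation, and \eqref{conc} now holds on unit balls. We must show that $T_*>c$. Choose $\la$ so small that $\la\|D^2\psi(0)\|\le\ep_0$. By H\"older's inequality,
$$\sup_za_{G_1}(0)\les\ep_0^2 .$$

\subsection{Removing the boundary values}
Regard $\M$ as a submanifold of $\R^d$, and let $\Pi(\phi)$ be the orthogonal projection onto $T_\phi\M$, so that $D=\Pi(\phi)\pa$. The boundary values of $u$ are tangential derivatives of the rescaled $\Phi$. They are $O(\rho)$ in $C^2$, with a constant depending on $\Phi$. If $\rho_0$ is small, they therefore have an extension $\Gamma$, with components in $\R^d$, such that $\|\Gamma\|_{C^2}\le\ep_0$. Then
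$$w=\eta\big(u-\Pi(\phi)\Gamma\big)$$
vanishes on $\pa\Om$. The chain rule gives
$$|D(\Pi(\phi)\Gamma)|\les\ep_0(1+|\psi|),\qquad|\Box(\Pi(\phi)\Gamma)|\les\ep_0(1+|\psi|^2+|D\psi|).$$
By \eqref{u1}, we have on $G_3$
\begin{gather*}
|Dw|\les|\Psi|+|D\Psi|+\ep_0,\\
F=|\Box w|+\cR|w|\les\cF+|\Psi|+|D\Psi|+|\psi|^2+\ep_0 .
\end{gather*}
Assume $\cA\le\de_0$. By \eqref{n1}, and \eqref{n4} with $y=z$,
\begin{equation}\label{w1}
\|Dw\|^2\les a+\ep_0^2,\qquad\int_\Om F|Dw|\les n+a+\ep_0^2 .
\end{equation}
Conversely, \eqref{u2} gives
\begin{equation}\label{w2}
|D\Psi|\les|Dw|+|\Psi|+\la|\psi|^3+\ep_0\qquad\text{on }G_1 .
\end{equation}

\subsection{Lower bound for the lifespan}
Integration in time gives $\|\Psi(t)\|_{L^2(G_1)}\les\ep_0+T\cA^{1/2}$. By \eqref{n1}, $\la\||\psi|^3\|_{L^2(G_1)}\les\cA^{3/2}$. Hence the energy estimate \eqref{EN}, with \eqref{w1} and \eqref{w2}, yields
\begin{equation}\label{Aloc}
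\cA\les\ep_0^2+\cN+T\cA+\cA^3 .
\end{equation}
Likewise, the boundary estimate \eqref{RE}, with \eqref{w1}, \eqref{w2}, \eqref{n1} and \eqref{n2}, yields
$$\cB\les\ep_0^2+\cA+\cN+\cA^2\cB .$$
We combine the last inequality with Proposition \ref{prop-N}, decreasing $\de_0$ if necessary. This gives $\cB\les\ep_0^2+\cA$, and then $\cN\les\cA(\ep_0^2+\cA)$. So \eqref{Aloc} becomes
$$\cA\le C\ep_0^2+C(T+\cA)\cA .$$

Let $c=\min(1,1/(4C))$, and let $\ep_0$ be small. A continuity argument shows that $\cA\le2C\ep_0^2$ for all $T<T_*$ with $T\le c$. Suppose that $T_*\le c$. Since $\psi$ has bounded support and $\la>0$ is fixed, the norms in Lemma \ref{lem-cont} are then bounded, which is impossible. This proves Theorem \ref{thm-large}.

\section{The problem with small data}\label{sec-small}

In this section we prove Theorem \ref{thm-small}, working in the global setting. Take
$$\la=\frac{\ep}{\ep+\|D^2\psi(0)\|},$$
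so that $a(0)\les\ep^2$. We assume $\cA\le\de_0$, and decrease $\de_0$ as needed. Since $\Phi$ is constant, both $u$ and
$$v=(\psi_0,\la D_t\psi_0)$$
vanish on $\pa\Om$. The components of $v$ are among those of $\Psi$, so $|\Box v|+\cR|v|\les\cF$.

\subsection{Reduction to time derivatives}
We claim that, for $\zeta=1$ and for $\zeta=\jx^{-5/6}$,
\begin{equation}\label{ell}
\|\zeta\Psi\|+\|\zeta D\Psi\|\les\|\zeta Dv\|+\|\zeta\psi\| .
\end{equation}
First apply Lemma \ref{lem-ell} to $\theta=(\psi_j)$, for which $\dv\theta=D_t\psi_0$ and $\curl\theta=0$. This gives
\begin{equation}\label{ell1}
\|\zeta D\psi\|\les\|\zeta D\psi_0\|+\|\zeta\psi\|+\|\zeta|\psi|^2\| .
\end{equation}
Next apply it to $\theta=D_x(\psi(Z_\be))$, which is normal on $\pa\Om$. Set
$$\mathcal E=|DD_t\psi_0|+|\psi|+|D\psi|+|\psi|^2+|\psi||D\psi|+|\psi|^3 .$$
Since $D_jD_j\psi_\ga=D_t^2\psi_\ga+\cC=D_\ga D_t\psi_0+\cC$, the quantities $\dv\theta$, $\curl\theta$ and $(1+|\psi|)\theta$ are all $O(\mathcal E)$. Hence
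$$\|\zeta D^2\psi(\pa_j,\pa_k,Z_\be)\|\les\|\zeta\mathcal E\| .$$
Modulo $\cC$, the remaining components of $D^2\psi(\cdot,\cdot,Z_\be)$ are combinations of $D^2\psi(\pa_j,\pa_k,Z_0)$ and $DD_t\psi_0$. By \eqref{alg}, it follows that $\|\zeta D^2\psi\|\les\|\zeta\mathcal E\|$. We multiply this by $\la$ and use \eqref{ell1}, to get
$$\|\zeta\Psi\|+\|\zeta D\Psi\|\les\|\zeta Dv\|+\|\zeta\psi\|+\big(\|\psi\|_{L^4}+\la\||\psi|^2\|_{L^4}\big)\|\zeta\Psi\|_{L^4}.$$
By \eqref{n1} and \eqref{S1}, the last term is $O(\cA^{1/2})$ times the left side. This proves \eqref{ell}.

\subsection{General domains}
The energy $\|\psi(t)\|^2$ is conserved. So \eqref{EN} for $v$, together with \eqref{n4} and \eqref{ell}, gives
\begin{equation}\label{Aglob}
\cA\les\ep^2+\cN .
\end{equation}
Define the local energy
$$\cL=\int_0^T\!\!\int_\Om\jx^{-5/3}\big(|\Psi|^2+|D\Psi|^2\big)dxdt .$$
We apply \eqref{RE} to $u$, recalling that $\Om'$ is bounded. By \eqref{u1}, \eqref{u2}, \eqref{n2}, \eqref{n4} and the trace inequality,
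$$\cB\les\cA+\cL+\cN+\cA^2\cB .$$
Together with Proposition \ref{prop-N}, this yields
\begin{equation}\label{Nglob}
\cN\les\cA(\cA+\cL).
\end{equation}
On any domain we have $\cL\le T\cA$. Hence $\cA\les\ep^2+(1+T)\cA^2$. By continuity, $\cA\les\ep^2$ as long as $T\le c\ep^{-2}$, provided that $c$ and $\ep_1$ are small. Lemma \ref{lem-cont} then gives $T_*>c\ep^{-2}$.

\subsection{Star-shaped obstacles}
In this case we show that
\begin{equation}\label{Lglob}
\cL\les\cA+\cN,
\end{equation}
uniformly in $T$. By \eqref{LE}, and \eqref{n4} with $y=0$, we have $\iint\jx^{-5/3}|Dv|^2\les\cA+\cN$. In view of \eqref{ell}, it remains to prove the same bound for
$$\cL_0=\iint\jx^{-5/3}|\psi|^2 .$$

The stress tensor of the wave map is divergence free. So \eqref{mult1} holds with $\psi$ in place of $Dw$, and with $F=0$. To replace \eqref{mult2}, fix a smooth function $\Theta\ge0$ on $\M$ which equals $\frac12\dist(\cdot,p)^2$ near $p$, and let $\varrho=\dist(\phi,p)$. The gradient of $\Theta$ at $\phi$ is $O(\varrho)$, and its Hessian differs from the metric by $O(\varrho^2)$. Therefore
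$$\pa^\al\pa_\al(\Theta(\phi))=\psi^\al\cdot\psi_\al+O(\varrho^2|\psi|^2).$$
Since $\Theta(\phi)$ vanishes to second order on $\pa\Om$, it follows that
$$\frac d{dt}\int_\Om\ell\,\pa_t(\Theta(\phi))=\int_\Om\big(-\ell\,\psi^\al\cdot\psi_\al+\Theta(\phi)\Delta\ell+O(\ell\varrho^2|\psi|^2)\big).$$
We choose $X$ and $\ell$ as in \eqref{choice}, and argue as in Lemma \ref{lem-LE}. The terms at $t=0,T$ are $O(\cA)$, since $\|\varrho/|x|\|\les\|\psi\|$ by \eqref{S1}. We obtain
$$\cL_0\les\cA+\iint\jx^{-1}\varrho^2|\psi|^2 .$$

By Young's inequality, $\jx^{-1}\varrho^2\le\de\jx^{-5/3}+C_\de\varrho^5$ for any $\de>0$. Extended by zero, $\varrho$ is a compactly supported Lipschitz function on $\R^4$ with $|\nabla\varrho|\le|\psi|$. The Gagliardo-Nirenberg inequality, \eqref{S1} and \eqref{n3} give
$$\|\varrho\|_{L^\infty}^5\les\|\nabla\varrho\|_{L^{16/3}}^4\|\varrho\|_{L^4}\les n\,\cA^{1/2}.$$
Taking $\de$ small, we conclude that $\cL_0\les\cA+\cA^{3/2}\cN$. This proves \eqref{Lglob}.

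From \eqref{Nglob} and \eqref{Lglob} we get $\cN\les\cA^2$, and so $\cA\les\ep^2+\cA^2$ by \eqref{Aglob}. A continuity argument now gives
$$\cA+\cL\les\ep^2,\qquad\cN\les\ep^4\qquad\text{for all }T<T_* .$$
By Lemma \ref{lem-cont}, $T_*=\infty$. The stated estimates follow from these bounds and the choice of $\la$. This completes the proof of Theorem \ref{thm-small}.

\end{document}
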